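\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\F{\mathcal F}
\newcommand\Lam{\mathcal L}
\newcommand\eps{\varepsilon}
\newcommand\qc{^{\mathrm{qc}}}
\newcommand\rc{^{\mathrm{rc}}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}

\title[Three-phase composites]{Geometric parameters of three-phase composites and the relaxation of three wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the set of tensors of geometric parameters of periodic mixtures of three phases, in every dimension and for all volume fractions. This problem was left open by Firoozye and Kohn in 1993. The set is the closure of the set of tensors of laminates, and its support function is the solution of an envelope problem on a triangle. Consequently the quasiconvex and rank-one convex envelopes of every three-well energy $\min_i(|F-A_i|^2+w_i)$ coincide, and the possible second order terms in the effective conductivity of a three-phase composite are exactly the limits of those of laminates. The corresponding statements for four phases are false in dimension four and above. The proof combines the heat flow with null Lagrangians whose coefficients depend on the local volume fractions.
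\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

A material that can form microstructure is modelled by a nonconvex energy $W$ on the space $\R^{m\times d}$ of matrices. Its macroscopic energy is the quasiconvex envelope $W\qc$. If only repeated layering is allowed one obtains instead the rank-one convex envelope $W\rc\ge W\qc$, which is much more accessible. This paper is concerned with the {\em multiwell energies}
\begin{equation}\label{wells}
W(F)=\min_{1\le i\le N}\big(|F-A_i|^2+w_i\big),
\end{equation}
where $A_i\in\R^{m\times d}$, $w_i\in\R$ and $|\cdot|$ is the Euclidean norm.

A periodic arrangement $\chi$ of the $N$ phases enters the energy only through its volume fractions $\theta$ and one further tensor $G(\chi)$, the {\em tensor of geometric parameters}. This is the second moment of the H-measure of $\chi$ in the sense of Tartar \cite{Ta}. It is also the second order term in the effective conductivity of the arrangement at weak contrast. The basic problem is to find the closure $\F_\theta$ of the set of tensors that occur.

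For two phases the answer is known, and so is $W\qc$ \cite{Ko,Pi}. Kohn \cite{Ko} pointed out that three phases are much harder. Firoozye and Kohn \cite{FK} introduced the sets $\F_\theta$ for the energies \eqref{wells}, gave an explicit outer bound, and left their determination open. Subsequent work on three phases has examined which extreme points of such outer bounds are attained. Smyshlyaev and Willis \cite{SW} realised many of them by laminates. Others are excluded by \v Sver\'ak's theorem on three incompatible gradients \cite{Sv2}. Palombaro and Smyshlyaev \cite{PS}, building on M\"uller's theorem on diagonal matrices \cite{Mu}, settled the case of extremal H-measures carried by three independent directions in $\R^3$. Where an outer bound fails to be attained, these results do not locate the true boundary of $\F_\theta$.

Our main theorem describes the whole set. Laminates are defined in Section \ref{lamin}. A {\em $Q$-barrier} (Definition \ref{defbar}) is a function on the simplex of volume fractions that satisfies a convexity condition determined by a biquadratic form $Q$.

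\begin{theorem}\label{main}
Let $N\le3$ and $d\ge1$, and let $\theta$ be a vector of volume fractions. For a tensor $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is a limit of tensors of periodic mixtures with volume fractions $\theta$, that is, $G\in\F_\theta$;
\item $G$ is a limit of tensors of laminates with volume fractions $\theta$;
\item $\ip QG\ge B(\theta)$ for every biquadratic form $Q$ and every $Q$-barrier $B$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{three}
If $N\le3$, or more generally if $A_1,\dots,A_N$ lie in a two-dimensional affine subspace, then the energy \eqref{wells} satisfies $W\qc=W\rc$.
\end{corollary}

Lemma \ref{formulae} below gives a formula for the common envelope. The number three is best possible.

\begin{theorem}\label{four}
If $N=4$ and $d\ge4$ then statement {\rm(1)} of Theorem {\rm\ref{main}} does not imply {\rm(2)}. Moreover, there is an energy \eqref{wells} on $\R^{6\times d}$ with four wells such that $W\qc(0)<W\rc(0)$.
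\end{theorem}

In Section \ref{conduct} we apply Theorem \ref{main} to the effective conductivity, regarded as an analytic function of the conductivities of three phases. We describe its possible Taylor polynomials of degree two, and we give a rational Herglotz function that cannot be approximated by composites of any dimension.

The main step is the inequality in Proposition \ref{heat}. We smooth a mixture by the heat flow and follow a barrier along the flow. The resulting integrand is a quadratic form in the gradient which is nonnegative on matrices of rank one. For three phases, Terpstra's theorem \cite{Te} makes it nonnegative on all matrices after the addition of $2\times2$ minors. The coefficients of the minors vary from point to point, but they are functions of only two volume fractions, and for this reason the added terms still integrate to zero.

Following a Bellman function along the heat flow is a method from the theory of singular integrals \cite{PV,NV}, where its connection with laminates is known \cite{BSV}. Variable weights in the translation method were used, in a different way, by Nesi \cite{Ne}. The example behind Theorem \ref{four} starts from \v Sver\'ak's three plane waves \cite{Sv1}, in the piecewise constant form due to James and Milton (see \cite[Chapter 31]{Mi}).

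\section{Preliminaries}\label{prelim}

Let $\T^d=\R^d/\Z^d$. Integrals without a stated domain are over $\T^d$. The Fourier coefficients of a function $X$ on $\T^d$ are written $\widehat X(k)$, and its mean is written $\overline X$.

Let $V$ be a finite-dimensional real vector space. A {\em biquadratic form} on $V\times\R^d$ is a function
\[
Q(v,n)=\sum_{i,j,a,b}Q^{ij}_{ab}\,v_iv_jn_an_b ,
\]
where the real coefficients are symmetric in $i,j$ and in $a,b$. For $v\in V$ and $n\in\R^d$ put
\[
[v,n]=(v\otimes v)\otimes(n\otimes n)\in S^2V\otimes S^2\R^d .
\]
For $v$ in the complexification of $V$ put $[v,n]=[\re v,n]+[\im v,n]$. The biquadratic forms are the linear functionals on $S^2V\otimes S^2\R^d$, with the pairing $\ip Q{[v,n]}=Q(v,n)$.

If $X$ is a square integrable map from $\T^d$ to an affine space parallel to $V$, we define
\begin{equation}\label{defG}
G(X)=\sum_{k\in\Z^d\setminus\{0\}}\big[\widehat X(k),\,k/|k|\big].
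\end{equation}
This is a continuous quadratic function of $X-\overline X\in L^2$. We write $G(X,Y)$ for the associated symmetric bilinear map. By Parseval's identity, if $c$ is a quadratic form on $V$, then
\begin{equation}\label{parseval}
\ip Q{G(X)}=\int c(X-\overline X)\qquad\text{for }Q(v,n)=c(v)|n|^2 .
\end{equation}

Let $\Sigma$ be the simplex in $\R^N$ whose vertices are the standard basis vectors $e_1,\dots,e_N$. Unless we say otherwise, $V=\{v\in\R^N:\sum v_i=0\}$.

\begin{definition}
A {\em mixture} is a measurable map $\chi:\T^d\to\{e_1,\dots,e_N\}$. Its {\em volume fractions} are the coordinates of $\overline\chi\in\Sigma$. For $\theta\in\Sigma$, the set $\F_\theta$ is the closure of $\{G(\chi):\chi\text{ is a mixture and }\overline\chi=\theta\}$.
\end{definition}

The set $\F_\theta$ is compact. A small change in the volume fractions can be made by altering a mixture on a set of small measure. Hence, for mixtures $\chi_r$,
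\begin{equation}\label{closed}
\overline{\chi_r}\to\theta\ \text{ and }\ G(\chi_r)\to G\qquad\text{imply}\qquad G\in\F_\theta .
\end{equation}

\section{Laminates}\label{lamin}

Suppose that two mixtures are layered in the proportions $t$ and $1-t$, with unit normal $n$, on a scale much larger than their periods. The following definition records the effect on $G$.

\begin{definition}\label{deflam}
The sets $\Lam_\theta$, $\theta\in\Sigma$, form the smallest family with the following two properties.
\begin{enumerate}
\item $0\in\Lam_{e_i}$ for each $i$.
\item If $G'\in\Lam_{\theta'}$, $G''\in\Lam_{\theta''}$, $0\le t\le1$ and $|n|=1$, then
\[
tG'+(1-t)G''+t(1-t)[\theta'-\theta'',n]\ \in\ \Lam_{t\theta'+(1-t)\theta''}.
\]
\end{enumerate}
The elements of $\Lam_\theta$ are the {\em tensors of laminates} with volume fractions $\theta$.
\end{definition}

It is well known that these tensors belong to $\F_\theta$ \cite{Ko,SW}. We prove a slightly more general statement, which will be needed in Section \ref{fourphases}.

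\begin{lemma}\label{subst}
Let $X:\T^d\to\Sigma$ take finitely many values $p_\alpha$ on disjoint measurable sets $U_\alpha$, and let $G_\alpha\in\F_{p_\alpha}$. Then
\[
G(X)+\sum_\alpha|U_\alpha|\,G_\alpha\in\F_{\overline X}.
\]
\end{lemma}

\begin{proof}
For bounded periodic functions $f$ and $g$ we have $\int f(x)g(rx)\,dx\to\int f\int g$ as the integer $r$ tends to infinity. In particular
\begin{equation}\label{RL}
\|f\,g(r\,\cdot)\|_2\to\|f\|_2\|g\|_2 .
\end{equation}
Let $X$, $\phi_\alpha$ and $Y_\alpha$ be any bounded functions, where the $\phi_\alpha$ are real and the $Y_\alpha$ are $V$-valued with mean zero. Put $Z_r(x)=X(x)+\sum_\alpha\phi_\alpha(x)Y_\alpha(rx)$. We claim that
\begin{equation}\label{twoscale}
G(Z_r)\to G(X)+\sum_{\alpha,\beta}\Big(\int\phi_\alpha\phi_\beta\Big)G(Y_\alpha,Y_\beta).
\end{equation}

Suppose first that all the functions are trigonometric polynomials. For large $r$ the frequencies $k+rl$ that occur in $Z_r$ are distinct. If $l\neq0$, the coefficient at $k+rl$ is $\sum_\alpha\widehat\phi_\alpha(k)\widehat Y_\alpha(l)$, and the direction of $k+rl$ tends to that of $l$. Summing over $k$ by Parseval's identity gives \eqref{twoscale}. The general case follows by approximation in $L^2$, in view of \eqref{RL}.

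Since $\F_{\overline X}$ is closed, we may assume that $G_\alpha=G(\chi_\alpha)$ for mixtures $\chi_\alpha$ of mean $p_\alpha$. Take $\phi_\alpha=1_{U_\alpha}$ and $Y_\alpha=\chi_\alpha-p_\alpha$. Then $Z_r$ is a mixture whose mean tends to $\overline X$. The lemma follows from \eqref{twoscale} and \eqref{closed}.
\end{proof}

\begin{proposition}\label{inner}
For every $N$, the set $\Lam_\theta$ is a non-empty convex subset of $\F_\theta$.
\end{proposition}

\begin{proof}
It is non-empty by induction on the number of non-zero coordinates of $\theta$. Convexity is the case $\theta'=\theta''$ of property (2).

For the inclusion it is enough to check that the family $(\F_\theta)$ has the two properties in Definition \ref{deflam}. The first is clear. For the second, suppose that $n=k/|k|$ with $k\in\Z^d$. Let $X(x)$ be $\theta'$ if the fractional part of $k\cdot x$ is less than $t$, and $\theta''$ otherwise. All frequencies of $X$ are multiples of $k$, so $G(X)=t(1-t)[\theta'-\theta'',n]$, and Lemma \ref{subst} applies. Such directions $n$ are dense in the sphere, and $\F_\theta$ is closed.
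\end{proof}

\section{A dual description of laminates}\label{dual}

\begin{definition}\label{defbar}
Let $Q$ be a biquadratic form on $V\times\R^d$, and let $K$ be a convex subset of an affine space parallel to $V$. A function $B:K\to\R$ is {\em $Q$-convex} if
\begin{equation}\label{Qconvex}
B\big(tp+(1-t)p'\big)\le tB(p)+(1-t)B(p')+t(1-t)Q(p-p',n)
\end{equation}
for all $p,p'\in K$, $t\in[0,1]$ and unit vectors $n$. A {\em $Q$-barrier} is a $Q$-convex function $B$ on $\Sigma$ such that $B(e_i)\le0$ for all $i$.
\end{definition}

Fix $p_0\in K$. Condition \eqref{Qconvex} says that $p\mapsto B(p)+Q(p-p_0,n)$ is convex for each unit vector $n$. Thus a $Q$-convex function is continuous on the relative interior of $K$. For a $C^2$ function the condition reads
\begin{equation}\label{hess}
D^2B(p)[v,v]+2Q(v,n)\ge0\qquad\text{for all }v\in V,\ |n|=1 .
\end{equation}

\begin{lemma}\label{largest}
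The function
\[
B_Q(\theta)=\inf\{\ip QG:G\in\Lam_\theta\}
\]
is the largest $Q$-barrier.
\end{lemma}

\begin{proof}
The function $B_Q$ is finite by Proposition \ref{inner}. The two properties in Definition \ref{deflam} show that it is a $Q$-barrier. If $B$ is any $Q$-barrier, then the family of sets $\{G:\ip QG\ge B(\theta)\}$ has those two properties. It therefore contains the family $(\Lam_\theta)$, and so $B\le B_Q$.
\end{proof}

Since $\Lam_\theta$ is convex, the separation theorem yields the following.

\begin{proposition}\label{bipolar}
For every $N$, a tensor $G$ lies in the closure of $\Lam_\theta$ if and only if $\ip QG\ge B(\theta)$ for every $Q$ and every $Q$-barrier $B$.
\end{proposition}

\begin{remark}
For two phases $B_Q(\theta)=\theta_1\theta_2\min_{|n|=1}Q(e_1-e_2,n)$, which is a quadratic function. For any $N$, quadratic barriers express only the identity \eqref{parseval} and the fact that $\ip QG\ge0$ when $Q\ge0$. We shall see in Section \ref{conduct} that other barriers are needed for three phases.
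\end{remark}

\section{Null Lagrangians with variable coefficients}\label{null}

For $\Xi\in\R^{2\times d}$ and $a<b$ let $M_{ab}(\Xi)=\Xi_{1a}\Xi_{2b}-\Xi_{1b}\Xi_{2a}$. We need the following theorem of Terpstra \cite{Te}; see also \cite[Chapter 5]{Da}.

\begin{theorem}\label{terpstra}
Let $H$ be a quadratic form on $\R^{2\times d}$ such that $H(v\otimes n)\ge0$ for all $v\in\R^2$ and $n\in\R^d$. Then there are real numbers $\lambda_{ab}$ such that $H+\sum_{a<b}\lambda_{ab}M_{ab}$ is nonnegative on $\R^{2\times d}$.
\end{theorem}

\begin{lemma}\label{variable}
Let $K\subset\R^2$ be compact. Let $H_p$, $p\in K$, be quadratic forms on $\R^{2\times d}$ that depend continuously on $p$ and are nonnegative on matrices of rank one. Then, for every smooth map $X:\T^d\to K$,
\[
\int H_{X(x)}\big(\nabla X(x)\big)\,dx\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\eps>0$. By Theorem \ref{terpstra} and continuity, each point of $K$ has a neighbourhood in $K$ on which
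\begin{equation}\label{translated}
H_p(\Xi)+\sum_{a<b}\lambda_{ab}M_{ab}(\Xi)\ge-\eps|\Xi|^2\qquad\text{for all }\Xi ,
\end{equation}
with constant coefficients $\lambda_{ab}$. The inequality is preserved by convex combinations. A partition of unity therefore gives smooth functions $\lambda_{ab}$ on $\R^2$ such that \eqref{translated} holds for every $p\in K$ with the coefficients $\lambda_{ab}(p)$.

Let $\Lambda(p_1,p_2)=\int_0^{p_1}\lambda_{ab}(s,p_2)\,ds$. Then
\[
\lambda_{ab}(X)M_{ab}(\nabla X)=\partial_a\big(\Lambda(X)\,\partial_bX_2\big)-\partial_b\big(\Lambda(X)\,\partial_aX_2\big),
\]
and this has integral zero. Hence $\int H_X(\nabla X)\ge-\eps\int|\nabla X|^2$. Let $\eps\to0$.
\end{proof}

\section{An inequality from the heat flow}\label{heatsec}

In this section $V$ is any finite-dimensional real vector space. We call $Q$ {\em diagonal} if $Q(v,n)=\sum_aQ_a(v)n_a^2$ for some quadratic forms $Q_a$ on $V$.

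\begin{proposition}\label{heat}
Suppose that $\dim V\le2$, or that $Q$ is diagonal. Let $B$ be $Q$-convex on a convex set $K$, and let $X:\T^d\to K$ be measurable with finitely many values. Then
\begin{equation}\label{jensen}
B(\overline X)\le\int B(X)+\ip Q{G(X)}.
\end{equation}
\end{proposition}

\begin{proof}
Replace $K$ by the convex hull of the values that $X$ takes on sets of positive measure, and replace $V$ by the subspace parallel to this hull. The hypotheses are preserved. We may thus assume that $K$ is a polytope in $V$ and that $\overline X$ is an interior point of $K$.

{\em Suppose first that $B$ is smooth and $Q$-convex near $K$.} Let $X_t=e^{t\Delta}X$. For $t>0$ this is a smooth map into $K$, since the heat kernel is a probability density. In $L^2$ it tends to $X$ as $t\to0$ and to $\overline X$ as $t\to\infty$. Integration by parts gives
\[
\frac d{dt}\int B(X_t)=-\int\sum_aD^2B(X_t)[\partial_aX_t,\partial_aX_t].
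\]
For a matrix $\Xi=(\Xi_{ia})$ with columns $\Xi_a\in V$, let
\[
\widetilde Q(\Xi)=\sum Q^{ij}_{ab}\,\Xi_{ia}\Xi_{jb}.
\]
By Parseval's identity,
\[
\int\widetilde Q(\nabla X_t)=\sum_{k\ne0}4\pi^2|k|^2e^{-8\pi^2|k|^2t}\,\ip Q{[\widehat X(k),k/|k|]} .
\]
The integral of the right hand side over $0<t<\infty$ is $\frac12\ip Q{G(X)}$. Consequently
\begin{equation}\label{identity}
\int B(X)+\ip Q{G(X)}-B(\overline X)=\int_0^\infty\!\!\int H_{X_t}(\nabla X_t)\,dx\,dt ,
\end{equation}
where
\[
H_p(\Xi)=2\widetilde Q(\Xi)+\sum_aD^2B(p)[\Xi_a,\Xi_a].
\]
The double integral converges absolutely, because $\int_0^\infty\!\int|\nabla X_t|^2=\frac12\|X-\overline X\|_2^2$.

For a unit vector $n$ we have $H_p(v\otimes n)=2Q(v,n)+D^2B(p)[v,v]$, which is nonnegative by \eqref{hess}. If $\dim V=2$, Lemma \ref{variable} shows that the inner integral in \eqref{identity} is nonnegative for each $t$. If $\dim V\le1$, every $\Xi$ has rank at most one, so $H_p\ge0$. If $Q$ is diagonal, then
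\[
H_p(\Xi)=\sum_a\big(2Q_a(\Xi_a)+D^2B(p)[\Xi_a,\Xi_a]\big),
\]
and each term is nonnegative by \eqref{hess}. In all cases \eqref{jensen} follows.

{\em Now let $B$ be an arbitrary $Q$-convex function on $K$.} For $0<s<1$ define
\[
B_s(p)=s^{-2}B\big(\overline X+s(p-\overline X)\big).
\]
This function is continuous and $Q$-convex on a convex neighbourhood of $K$. Condition \eqref{Qconvex} is invariant under translations and averaging. Hence the mollifications of $B_s$ are $Q$-convex near $K$, and they converge to $B_s$ uniformly on $K$. Thus \eqref{jensen} holds for $B_s$.

Finally, $B_s(\overline X)=s^{-2}B(\overline X)$. Applying \eqref{Qconvex} with $p'=\overline X$ and $t=s$, we find that $\limsup_{s\to1}B_s(p)\le B(p)$ for every $p\in K$. Since $X$ has finitely many values, we obtain \eqref{jensen} on letting $s\to1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

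(2)$\Rightarrow$(1) follows from Proposition \ref{inner}, and (3)$\Rightarrow$(2) from Proposition \ref{bipolar}.

(1)$\Rightarrow$(3). Since $N\le3$ we have $\dim V\le2$. Let $B$ be a $Q$-barrier and let $\chi$ be a mixture with mean $\theta$. By Proposition \ref{heat},
\[
B(\theta)\le\sum_i\theta_iB(e_i)+\ip Q{G(\chi)}\le\ip Q{G(\chi)}.
\]
The inequality passes to the closure $\F_\theta$. \qed

\begin{remark}\label{diagrem}
By Lemma \ref{largest} we may restate the theorem as
\[
\min_{G\in\F_\theta}\ip QG=B_Q(\theta).
\]
Whatever the dimension $d$, the right hand side is the largest function on a triangle that satisfies \eqref{Qconvex} and vanishes at the vertices. For diagonal $Q$ the same proof establishes this equation for every number of phases.
\end{remark}

\section{Relaxation of multiwell energies}\label{relax}

Let $W$ be given by \eqref{wells}. The envelope $W\rc$ is the largest function below $W$ that is convex on all segments in directions of rank one. The quasiconvex envelope is given by the standard formula \cite{Da}
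\[
W\qc(F)=\inf\Big\{\int W(F+\nabla u):u\in H^1(\T^d;\R^m)\Big\}.
\]
Write $A(p)=\sum p_iA_i$ and $w=(w_1,\dots,w_N)$, and let
\[
Q_A(v,n)=|A(v)|^2|n|^2-|A(v)n|^2 .
\]
For a unit vector $n$ we have
\begin{equation}\label{proj}
Q_A(v,n)=\min_{y\in\R^m}|A(v)-y\otimes n|^2 ,
\end{equation}
and the minimum is attained at $y=A(v)n$. The first formula in the next lemma is Kohn's \cite{Ko}; see also \cite{FK}.

\begin{lemma}\label{formulae}
For every $N$,
\begin{align}
W\qc(F)&=\inf_{\theta\in\Sigma}\Big(|F-A(\theta)|^2+w\cdot\theta+\min_{G\in\F_\theta}\ip{Q_A}G\Big),\label{fqc}\\
W\rc(F)&=\inf_{\theta\in\Sigma}\Big(|F-A(\theta)|^2+w\cdot\theta+B_{Q_A}(\theta)\Big).\label{frc}
\end{align}
\end{lemma}

\begin{proof}
For each $u$, the integral of $W(F+\nabla u)$ is the minimum over mixtures $\chi$ of
\[
\int\big(|F+\nabla u-A(\chi)|^2+w\cdot\chi\big).
\]
Fix $\chi$ and minimise over each Fourier coefficient of $u$ by means of \eqref{proj}. The result is $|F-A(\overline\chi)|^2+w\cdot\overline\chi+\ip{Q_A}{G(\chi)}$. This proves \eqref{fqc}.

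Let $R(F)$ be the right hand side of \eqref{frc}. Suppose that
\[
F=tF'+(1-t)F'',\quad F'-F''=y\otimes n,\quad\theta=t\theta'+(1-t)\theta'',
\]
where $|n|=1$, and put $v=\theta'-\theta''$. Then
\begin{multline}\label{split}
t|F'-A(\theta')|^2+(1-t)|F''-A(\theta'')|^2\\
=|F-A(\theta)|^2+t(1-t)|A(v)-y\otimes n|^2 .
\end{multline}
By \eqref{split}, \eqref{proj} and the $Q_A$-convexity of $B_{Q_A}$, we have $R(F)\le tR(F')+(1-t)R(F'')$. Taking $\theta=e_i$ shows that $R\le W$. Hence $R\le W\rc$.

For the reverse inequality we show that, for all $G\in\Lam_\theta$ and all $F$,
\[
W\rc(F)\le|F-A(\theta)|^2+w\cdot\theta+\ip{Q_A}G .
\]
This is clear for $\theta=e_i$ and $G=0$. To see that it is preserved by the operation in Definition \ref{deflam}(2), take
\[
y=A(v)n,\qquad F'=F+(1-t)\,y\otimes n,\qquad F''=F-t\,y\otimes n,
\]
and use \eqref{split} together with the rank-one convexity of $W\rc$.
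\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
For $N\le3$ the formulae \eqref{fqc} and \eqref{frc} agree, by Theorem \ref{main}.

Suppose more generally that the convex hull $K$ of the $A_i$ has dimension at most two. For $Z\in K$ let
\[
b(Z)=\inf\{w\cdot\theta+B_{Q_A}(\theta):\theta\in\Sigma,\ A(\theta)=Z\}.
\]
Then $b(A_i)\le w_i$. Since $Q_A(v,n)$ depends on $v$ only through $A(v)$, the function $b$ is $Q$-convex on $K$ for the form $Q(Z,n)=|Z|^2|n|^2-|Zn|^2$. Let $\chi$ be a mixture with mean $\theta$. Proposition \ref{heat}, applied to $X=A(\chi)$, gives
\[
b(A(\theta))\le w\cdot\theta+\ip{Q_A}{G(\chi)}.
\]
By \eqref{frc} we have $W\rc(F)\le|F-Z|^2+b(Z)$ for all $Z\in K$. Now \eqref{fqc} shows that $W\rc\le W\qc$. The reverse inequality follows from Proposition \ref{inner} and Lemma \ref{formulae}.
\end{proof}

\section{Conductivity functions}\label{conduct}

Let $\chi$ be a mixture, and give the phases conductivities $\sigma=(\sigma_1,\dots,\sigma_N)$ in the open right half-plane. The effective conductivity is the matrix $\sigma^*(\sigma)$ defined by
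\[
\sigma^*\xi=\int(\sigma\cdot\chi)(\xi+\nabla u),
\]
where $u$ is a periodic solution of $\operatorname{div}\big((\sigma\cdot\chi)(\xi+\nabla u)\big)=0$. Let $\mathbf 1=(1,\dots,1)$. For real $h$ and $\xi$ the standard expansion at weak contrast \cite{Ta,Mi} is
\begin{equation}\label{weak}
\xi\cdot\sigma^*(\mathbf 1+h)\xi=(1+h\cdot\overline\chi)|\xi|^2-\ip{Q_{h,\xi}}{G(\chi)}+O(|h|^3),
\end{equation}
where $Q_{h,\xi}(v,n)=(h\cdot v)^2(\xi\cdot n)^2$. These forms span the space of biquadratic forms. Hence the Taylor polynomial of degree two of $\sigma^*$ at $\mathbf 1$ carries exactly the same information as the pair $(\overline\chi,G(\chi))$. Theorem \ref{main} and \eqref{closed} now give the following.

\begin{corollary}
For three phases in $\R^d$, the limits of the Taylor polynomials of degree two of $\sigma^*$ at $\mathbf 1$ are exactly the polynomials given by \eqref{weak} from the pairs $(\theta,G)$ with $G$ in the closure of $\Lam_\theta$.
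\end{corollary}

The entry $f=\sigma^*_{11}$ is analytic and homogeneous of degree one. It has positive real part, it is real for positive $\sigma$, and $f(\mathbf 1)=1$. Let us call any such function a {\em normalised Herglotz function}. These properties underlie the analytic method for bounding effective parameters \cite{GP,Mi}. For two phases and $d\ge2$, every normalised Herglotz function is a limit of functions $\sigma_{11}^*$ \cite[Chapter 18]{Mi}. For three phases this is false.

\begin{proposition}\label{herglotz}
The function
\[
f(\sigma)=\frac{\sigma_1\sigma_2+16\,\sigma_1\sigma_3+25\,\sigma_2\sigma_3}{3(\sigma_1+4\sigma_2+9\sigma_3)}
\]
is a normalised Herglotz function. It is not a locally uniform limit of the functions $\sigma^*_{11}$ of three-phase mixtures, even if their dimension is allowed to vary.
\end{proposition}

\begin{proof}
Let $y=(1,2,-3)$ and $z=(5,-4,-1)$. The vectors $\mathbf 1,y,z$ are orthogonal. With $\tau=-\sum\sigma_iy_i\big/\sum\sigma_iy_i^2$ we have
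\[
3f(\sigma)=\sum\sigma_i-\frac{(\sum\sigma_iy_i)^2}{\sum\sigma_iy_i^2}=\sum\sigma_i|1+\tau y_i|^2 .
\]
Thus $f$ is a normalised Herglotz function, and
\begin{equation}\label{jet}
f(\mathbf 1+h)=1+\tfrac13(h_1+h_2+h_3)-\tfrac1{42}(y\cdot h)^2+O(|h|^3).
\end{equation}

Write $\alpha^\pm=\max(\pm\alpha,0)$, and define
\[
B(p)=(1-y\cdot p)^+(1+z\cdot p)^+ .
\]
This function vanishes at the three vertices of $\Sigma$ and equals $1$ at the centre. The identity
\[
2\alpha^+\beta^++\alpha^2+\beta^2=(\alpha^++\beta^+)^2+(\alpha^-)^2+(\beta^-)^2
\]
shows that its left hand side is convex. By scaling, $B+q_s$ is convex for every $s>0$, where
\[
q_s(v)=\tfrac12\big(s(y\cdot v)^2+s^{-1}(z\cdot v)^2\big).
\]
Hence $B$ is a barrier for the form $Q(v,n)=q_s(v)n_1^2+q_{1/s}(v)(|n|^2-n_1^2)$.

Given a mixture with mean $\theta$, let $-g(h)$ be the quadratic term in the expansion of $\sigma_{11}^*(\mathbf 1+h)$, and let
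\[
g'(h)=\sum\theta_ih_i^2-(\theta\cdot h)^2-g(h).
\]
By Theorem \ref{main}, \eqref{weak} and \eqref{parseval},
\begin{equation}\label{newbound}
s\big(g(y)+g'(z)\big)+s^{-1}\big(g(z)+g'(y)\big)\ge2B(\theta)\qquad\text{for all }s>0 .
\end{equation}
This inequality involves only Taylor coefficients of $\sigma_{11}^*$, and it does not depend on $d$. It therefore holds for every locally uniform limit.

For $f$, equation \eqref{jet} gives $\theta=\frac13\mathbf 1$ and
\[
g(y)=\tfrac{14}3,\qquad g'(y)=0,\qquad g(z)=0,\qquad g'(z)=14 .
\]
So \eqref{newbound} would read $\frac{56}3s\ge2$, which fails for small $s$.
\end{proof}

\begin{remark}
The obstruction here is of the kind found in \cite{Sv2,Mu,PS}. The barrier turns it into an explicit inequality which is uniform in the dimension. For isotropic planar composites, constraints beyond the analytic ones also follow from Nesi's bounds \cite{Ne}.
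\end{remark}

\section{Laminates do not suffice for four phases}\label{fourphases}

In this section we prove Theorem \ref{four}. Let $N=4$, $d\ge4$ and $\beta=1/30$. Put
\begin{gather*}
v_1=(1,0,0),\qquad v_2=(0,1,0),\qquad v_3=(0,0,1),\\
v_4=(1,-\beta,0),\qquad v_5=(0,1,-\beta),\qquad v_6=(-\beta,0,1).
\end{gather*}
The definitions in Sections \ref{prelim} to \ref{dual} are affinely invariant. We may therefore identify $V$ with $\R^3$, and $\Sigma$ with the tetrahedron whose vertices are
\[
P_1=31v_1,\qquad P_2=31v_2,\qquad P_3=31v_3,\qquad P_4=0 .
\]
Note that $31\beta=1+\beta$. Let $p^*=(\frac13,\frac13,\frac13)$.

Let $n_1,n_2,n_4,n_5$ be the first four standard basis vectors of $\R^d$, and put $n_3=n_1+n_2$ and $n_6=n_4+n_5$. Let $L\subset\R^{3\times d}$ be the span of the six matrices $v_r\otimes n_r$, and define the biquadratic form
\[
Q(v,n)=\operatorname{dist}(v\otimes n,L)^2 .
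\]

\begin{lemma}\label{zeros}
If $Q(v,n)=0$ and $v,n\neq0$, then $v$ is parallel to one of $v_1,\dots,v_6$.
\end{lemma}

\begin{proof}
If $v\otimes n=\sum t_rv_r\otimes n_r$, then its first four columns are
\[
t_1v_1+t_3v_3,\qquad t_2v_2+t_3v_3,\qquad t_4v_4+t_6v_6,\qquad t_5v_5+t_6v_6,
\]
and any further columns are zero. All the columns are multiples of $v$. The first two are therefore linearly dependent, which forces $t_1t_2=t_1t_3=t_2t_3=0$. If one of these two columns is non-zero, then $v$ is parallel to $v_1$, $v_2$ or $v_3$. The vectors $v_4,v_5,v_6$ are also linearly independent, so the same argument applies to the third and fourth columns.
\end{proof}

\begin{lemma}\label{attained}
There is $G\in\F_{p^*}$ such that $\ip QG=0$.
\end{lemma}

\begin{proof}
Let $\phi$ be the $1$-periodic function on $\R$ that is the indicator of $(0,\frac13)$ on $[0,1)$. Put
\[
X(x)=\big(\phi(x_1),\,\phi(x_2),\,\phi(-x_1-x_2)\big).
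\]
Its mean is $p^*$. The frequencies of its $r$th component are multiples of $n_r$, so $\ip Q{G(X)}=0$. The three components are never all equal to $1$. Hence the values of $X$ are among the seven vertices of the unit cube other than $(1,1,1)$.

By Lemma \ref{subst} and Proposition \ref{inner}, it is enough to find, for each of these seven points $p$, a tensor in $\Lam_p$ annihilated by $Q$. Every point of an edge $[P_4,P_r]$ has such a tensor, obtained by layering with normal parallel to $n_r$. This accounts for $0,v_1,v_2,v_3$. The point $(1,1,0)$ lies on the segment from $P_1$ to the point $(1+\beta)v_2$ of $[P_4,P_2]$. This segment is parallel to $v_4$, so one further layering, with normal $n_4$, gives the required tensor. The points $(0,1,1)$ and $(1,0,1)$ are treated in the same way, using $v_5$ and $v_6$.
\end{proof}

\begin{lemma}\label{cubic}
There is a continuous $Q$-barrier $B$ such that $B(p^*)>0$.
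\end{lemma}

\begin{proof}
Let
\[
\psi(p_1,p_2,p_3)=p_3\big((p_1+\beta p_3)^2-(1+\beta)^2\big).
\]
This vanishes at the four vertices of $\Sigma$. Its second derivatives in the directions $v_1,\dots,v_6$ are, in order,
\[
2p_3,\qquad0,\qquad\gamma,\qquad2p_3,\qquad\beta^2\gamma,\qquad0,
\]
where $\gamma=4\beta p_1+6\beta^2p_3$. All of them are nonnegative on $\Sigma$. Define
\[
\Psi(p)=p_1p_2p_3+\beta\big(\psi(p_1,p_2,p_3)+\psi(p_2,p_3,p_1)+\psi(p_3,p_1,p_2)\big).
\]
Cyclic permutation of the coordinates permutes $v_1,v_2,v_3$ and also $v_4,v_5,v_6$. The product $p_1p_2p_3$ is affine in the directions $v_1,v_2,v_3$. Its second derivative in the direction $v_4$ is $-2\beta p_3$, and this is cancelled by the term $\beta\psi(p_1,p_2,p_3)$. By symmetry, $D^2\Psi[v_r,v_r]\ge0$ on $\Sigma$ for all six values of $r$. Moreover, $\Psi$ vanishes at the vertices, and
\[
\Psi(p^*)=\frac1{27}-\frac89\,\beta(1+\beta)^2>0 ,
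\]
since $\beta(1+\beta)^2=961/27000<1/24$.

Let $\Psi_\eps(p)=\Psi(p)+\eps\big(|p|^2-31(p_1+p_2+p_3)\big)$, where $\eps>0$ is so small that $\Psi_\eps(p^*)>0$. This function also vanishes at the vertices. Consider the compact set of triples $(p,v,n)$ with $p\in\Sigma$ and $|v|=|n|=1$. On it $Q\ge0$, and by Lemma \ref{zeros} we have $D^2\Psi_\eps(p)[v,v]>0$ wherever $Q(v,n)=0$. Hence there is $C>0$ such that
\[
D^2\Psi_\eps(p)[v,v]+2C\,Q(v,n)\ge0
\]
on the whole set. By \eqref{hess}, $B=\Psi_\eps/C$ is a $Q$-barrier.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
By Lemma \ref{cubic} and Proposition \ref{bipolar}, the tensor $G$ of Lemma \ref{attained} is not in the closure of $\Lam_{p^*}$. This proves the first assertion.

Let $E_1,\dots,E_6$ be an orthonormal basis of $L$. For $p\in\R^3$ let $A(p)$ be the $6\times d$ matrix with rows $p^TE_j$. Then $|A(v)n|$ is the norm of the orthogonal projection of $v\otimes n$ onto $L$. Therefore
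\[
Q_A(v,n)=Q(v,n)+c(v)|n|^2,\qquad\text{where }c(v)=|A(v)|^2-|v|^2 .
\]
Define $W$ by \eqref{wells} with
\[
A_i=A(P_i),\qquad w_i=|P_i-p^*|^2-|A(P_i)|^2 .
\]
Let $p=\sum\theta_iP_i$ and $G\in\F_p$. By \eqref{parseval},
\[
\ip{Q_A}G=\ip QG+\sum_i\theta_ic(P_i)-c(p),
\]
and consequently
\[
|A(p)|^2+w\cdot\theta+\ip{Q_A}G=|p-p^*|^2+\ip QG .
\]
Lemmas \ref{formulae} and \ref{attained} now give $W\qc(0)=0$. On the other hand, $B_Q\ge\max(B,0)$, where $B$ is the barrier of Lemma \ref{cubic}. Hence
\[
W\rc(0)=\inf_{p\in\Sigma}\big(|p-p^*|^2+B_Q(p)\big)\ge\min_{p\in\Sigma}\big(|p-p^*|^2+B(p)^+\big)>0 .\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{conclude}

Theorem \ref{main} replaces an optimisation over all three-phase microstructures in $\R^d$ by an envelope problem on a triangle. We do not have a closed formula for the envelope $B_Q$ in general, but it can be approached from both sides. To bound it from above, start with the function that is $0$ at the vertices and $+\infty$ elsewhere, and repeatedly replace it by the infimum of the right hand side of \eqref{Qconvex}. The iterates decrease to $B_Q$, and the choices made along the way describe nearly optimal laminates. Every barrier bounds $B_Q$ from below, and by Theorem \ref{main} that bound is valid for all microstructures.

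The method depends on the multiplier $Q(v,n)$ being quadratic in $n$. It thus determines the second moments of three-phase H-measures, but not the H-measures themselves. In particular we have not settled the three-well problem of linearised elasticity \cite{Ko,SW}, in which the multiplier is of degree four in $n$ even for isotropic moduli. Nor does the method describe three-phase conductivity functions beyond second order.

Finally, Theorem \ref{four} uses two independent planes of normals. We do not know whether laminates give all the geometric parameters of four-phase mixtures in dimensions two and three. By Remark \ref{diagrem}, a form $Q$ that separates mixtures from laminates cannot be diagonal, whatever the number of phases.

\end{document}
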